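\documentclass[11pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\ve}{\varepsilon}
\newcommand{\bS}{\overline\Sigma}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\allowdisplaybreaks

\title[A sharp gradient estimate and Wulff symmetry]
{A Sharp Gradient Estimate and Wulff Symmetry\\ for Scalar Field Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that positive decaying solutions of the anisotropic equation
$-\Delta_p^Hu+u^{p-1}=u^{q-1}$, in $\R^n$ or in a convex cone with Neumann
condition, are Wulff symmetric and unique up to translation, for all
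$n\ge2$, $p>1$ and subcritical $q>p$. This extends the theorems of
Gidas--Ni--Nirenberg and Kwong to settings without reflections. The same
proof solves Serrin's overdetermined problem in these settings for every
power nonlinearity. The main step is a sharp pointwise gradient estimate,
obtained by a continuity argument.
\end{abstract}

\maketitle

\section{Introduction}

The scalar field equation
\begin{equation}\label{eq:nls}
-\Delta u+u=u^{q-1}\qquad\text{in }\R^n
\end{equation}
describes the standing waves of the nonlinear Schr\"odinger equation. Its
positive decaying solutions are radial by Gidas, Ni and Nirenberg
\cite{GNN}, and hence unique up to translation by Kwong \cite{Kwong}; see
\cite{DPR,SerrinZou,SerrinTang} for the $p$-Laplacian. The symmetry is proved
by moving planes, as is Serrin's theorem \cite{Serrin} that a bounded domain
is a ball if it carries a positive solution of $-\Delta u=f(u)$ with zero
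Dirichlet and constant Neumann data.

Reflections are not available when the Euclidean length of the gradient is
replaced by another norm, or when $\R^n$ is replaced by a convex cone. The
isoperimetric sets are then Wulff balls, and it is natural to ask whether the
two symmetry theorems survive. Positive answers are known for minimizers and
for some special nonlinearities, which we recall below. To our knowledge the
question has remained open for \eqref{eq:nls} itself and, in dimension
$n\ge3$, for Serrin's problem with $f(u)=\lambda u$.

Our starting point is the sharp gradient estimate of Lee, Li and Wei
\cite{LLW} for the Lane--Emden system. They first prove a crude member of a
one-parameter family of estimates. Once the estimate holds for one value of
the parameter, it can fail only slightly for nearby values, and a strictly
positive term in the Bernstein inequality rules out a slight failure. The
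estimate thus propagates to the optimal value. Their motivation comes from
Obata-type arguments, where a pointwise bound fixes a sign in an integral
identity. We carry out this plan for the symmetry problem. The parameter is
the height of a radial solution, and the integral identity is Pohozaev's.

Let $n\ge2$, $1<p<\infty$ and $p'=p/(p-1)$. Put $p^*=np/(n-p)$ if $p<n$, and
$p^*=\infty$ otherwise. Let $H$ be a norm on $\R^n$ such that, away from the
origin, $H$ is $C^3$ and $D^2(H^2)$ is positive definite. We denote the dual
norm by $H_0$ and set
\[
a(\xi)=H(\xi)^{p-1}\nabla H(\xi),\qquad
\Delta_p^Hu=\dv a(\nabla u),\qquad
W_R(x_0)=\{x:H_0(x-x_0)<R\}.
\]
Let $\Sigma\subset\R^n$ be an open convex cone with vertex $0$ and outer
normal $\nu$. No smoothness is assumed, and $\Sigma=\R^n$ is allowed. We study
\begin{equation}\label{eq:main}
-\Delta_p^Hu=f(u)\quad\text{in }\Omega:=\Sigma\cap\{u>0\},\qquad
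a(\nabla u)\cdot\nu=0\quad\text{on }\partial\Sigma\cap\{u>0\}.
\end{equation}
A \emph{solution} is a nonnegative $u\in C(\bS)$, of class $W^{1,p}$ on
bounded open subsets of $\Sigma$, such that $\Omega$ is nonempty and
connected and
\begin{equation}\label{eq:weak}
\int_\Sigma a(\nabla u)\cdot\nabla\zeta=\int_\Sigma f(u)\zeta
\end{equation}
for all $\zeta\in W^{1,p}(\Sigma)$ vanishing outside a compact subset of
$\bS\cap\{u>0\}$. We consider two types of solutions.
\begin{itemize}
\item[(G)] $u>0$ in $\bS$ and $u(x)\to0$ as $|x|\to\infty$. In this case we
put $\tau=0$.
\item[(S)] $\Omega$ is bounded and, for a constant $\tau\ge0$,
$H(\nabla u(x))\to\tau$ as $u(x)\to0$, $x\in\Omega$.
\end{itemize}
Condition (S) is the weak form of Serrin's condition used in
\cite{GarofaloLewis}. It requires no regularity of $\partial\Omega$. Our main
results are as follows.

\begin{theorem}\label{thm:nls}
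Let $p<q<p^*$ and $f(t)=t^{q-1}-t^{p-1}$. Every solution of type {\rm(G)} has
the form
\[
u(x)=U\bigl(H_0(x-x_0)\bigr),\qquad \Sigma+\R x_0=\Sigma,
\]
where $U$ is a decreasing function depending only on $n,p,q$. In particular,
$x_0=0$ if $\Sigma$ contains no line.
\end{theorem}

\begin{theorem}\label{thm:serrin}
Let $q\ge1$, $\lambda>0$, $\tau>0$ and $f(t)=\lambda t^{q-1}$. If $u$ is a
solution of type {\rm(S)}, then $\Omega=\Sigma\cap W_R(x_0)$ for some $R>0$
and $x_0\in\bS$, and $u$ is a function of $H_0(x-x_0)$.
\end{theorem}

Both theorems follow from one statement. Let $0<B\le\infty$, and let $f$ be
continuous on $[0,B)$ and locally Lipschitz on $(0,B)$. Define
\[
F(t)=\int_0^tf(s)\,ds-\frac{\tau^p}{p'},\qquad
G(t)=nF(t)-\frac{n-p}{p}\,tf(t),\qquad \Phi=\frac Gf .
\]
We assume:
\begin{itemize}
\item[(F1)] There is $b\in[0,B)$, with $b+\tau>0$, such that $f<0$ on $(0,b)$
and $f>0$ on $(b,B)$.
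\item[(F2)] $\Phi$ is positive and strictly increasing on $(0,b)$. If
$b<s<t<B$ and $\Phi(s)\ge0$, then $\Phi(t)>\Phi(s)$.
\end{itemize}

\begin{theorem}\label{thm:general}
Assume {\rm(F1)} and {\rm(F2)}, and let $u<B$ be a solution of type {\rm(G)}
or {\rm(S)}. Then
\[
\Omega=\Sigma\cap W_R(x_0),\qquad u(x)=U\bigl(H_0(x-x_0)\bigr)
\quad\text{in }\Omega,
\]
where $x_0\in\bS$ and $x_0\cdot\nu=0$ a.e.\ on $\partial\Sigma\cap W_R(x_0)$.
The radius $R\in(0,\infty]$ and the decreasing function $U$ depend only on
$n,p,f,\tau$.
\end{theorem}

Since $\Phi=nt\bigl(\frac F{tf}-\frac{n-p}{np}\bigr)$, condition (F2) holds if
$F/(tf)$ is strictly increasing on each of $(0,b)$ and $(b,B)$ and exceeds
$\frac{n-p}{np}$ on $(0,b)$. In Theorems \ref{thm:nls} and \ref{thm:serrin}
this quotient is, respectively,
\begin{equation}\label{eq:examples}
\frac1q+\Bigl(\frac1p-\frac1q\Bigr)\frac1{1-t^{q-p}}\quad(b=1),
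\qquad\qquad
\frac1q-\frac{\tau^p}{p'\lambda t^q}\quad(b=0).
\end{equation}
Further examples are given in Remark \ref{rem:examples}.

The main step is the pointwise estimate
\begin{equation}\label{eq:goal}
H(\nabla u)\le\bigl|U'\bigl(U^{-1}(u)\bigr)\bigr|\qquad\text{in }\Omega,
\end{equation}
where $U$ is a radial solution selected by shooting. It uses only (F1), and
it is an identity for $u=U(H_0)$. Condition (F2) and the Pohozaev identity
then force equality for every solution.

For minimizers, symmetry in these settings follows from rearrangement
\cite{AFTL,LPT}. For general solutions, Berestycki and Pacella
\cite{BerestyckiPacella} adapted moving planes to planar sectors. The argument
of Lions \cite{Lions}, based on the isoperimetric inequality, was extended in
\cite{Serra,DPV}. It needs $f\ge0$, and either $p\ge n$ or $f$ comparable to a
nonincreasing function. Integral identities built on explicit solutions
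classify the solutions of the critical equation $-\Delta_p^Hu=u^{p^*-1}$ in
convex cones \cite{CFR}; see \cite{JiaLi} for a recent Riemannian version.
Serrin's problem with constant $f$ was solved for norms in
\cite{CianchiSalani,WangXia,BianchiniCiraolo} and for cones in
\cite{PacellaTralli,CiraoloRoncoroni}. Combining a gradient bound with the
Pohozaev identity is Weinberger's idea \cite{Weinberger} for $f=1$.

Gradient bounds modelled on one-dimensional solutions go back to Modica
\cite{Modica}; see \cite{CFV} for the anisotropic case. Comparison with radial
models, and the use of a larger dimension to make it strict, come from
eigenvalue estimates \cite{Kroger,BakryQian,Valtorta}. Radial models were
applied to overdetermined problems in \cite{ABM}. We use the maximum principle
in two-point form, as in \cite{AndrewsClutterbuck,AndrewsXiong}, since this
needs no boundary regularity. Finally, monotonicity conditions on $F/f$, and
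the comparison of the radial Pohozaev function with the flux, belong to the
uniqueness theory for radial solutions \cite{ErbeTang,PucciSerrin,SerrinTang}.
We do not use its theorems.

Section \ref{sec:basic} contains a contact lemma and the Pohozaev identity.
In Section \ref{sec:two} we discuss a model case, derive the two-point
inequality, and choose the radial profile and the multiplier. Section
\ref{sec:main} proves \eqref{eq:goal} by the continuity method and deduces
the theorems.

\section{Some preliminary lemmas}\label{sec:basic}

The norm $H_0$ is $C^3$ away from the origin, and for $z,\xi\ne0$
\begin{equation}\label{eq:dual}
H(\nabla H_0(z))=1,\qquad H_0(\nabla H(\xi))=1,\qquad
a(\nabla H_0(z))=\frac z{H_0(z)} .
\end{equation}
The map $a$ is odd and monotone, $a(\xi)\cdot\xi=H(\xi)^p$, and $Da(\xi)$ is
symmetric and positive definite for $\xi\ne0$. For a.e.\ $x\in\partial\Sigma$,
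\begin{equation}\label{eq:cone}
x\cdot\nu(x)=0,\qquad (x-z)\cdot\nu(x)\ge0\quad\text{for all }z\in\bS .
\end{equation}

From now on (F1) holds, $u<B$ is a solution of type (G) or (S), and
\[
M=\max u,\qquad w=H(\nabla u).
\]
Bounded weak solutions with bounded right-hand side are locally
$C^{1,\alpha}$ \cite{Tolksdorf}, so $u\in C^1(\Omega)$. By Schauder theory,
$u$ is $C^2$ in $\Omega\cap\{\nabla u\ne0\}$. If $\chi$ is Lipschitz and
vanishes near $0$, then $\chi(u)$ is admissible in \eqref{eq:weak}. The choice
$(u-M/2)_+$ shows that $M>b$.

Fix $L\in[M,B)$ and replace $f(t)$ by $f(\min\{t,L\})$. This does not affect
$u$. For $t>L$ we now have $\Phi'=n-\frac{n-p}p>0$. Hence (F1), and (F2) when
assumed, remain valid with $B=\infty$. We keep this normalization throughout.

\begin{lemma}\label{lem:contact}
Let $y\in\bS$ and $u(y)>0$. Let $\phi$ and $a(\nabla\phi)$ be $C^1$ near $y$,
with $\phi(y)=u(y)$.
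\begin{itemize}
\item[(a)] Suppose that, near $y$, $\phi<u$ in $\bS\setminus\{y\}$ and
$a(\nabla\phi)\cdot\nu\le0$ a.e.\ on $\partial\Sigma$. Then
$-\Delta_p^H\phi(y)\ge f(u(y))$.
\item[(b)] Suppose that $\phi\in C^2$, $\nabla\phi(y)\ne0$ and, near $y$,
$\phi\le u$ in $\bS$ and $a(\nabla\phi)\cdot\nu\le c$ a.e.\ on
$\partial\Sigma$ for a constant $c<0$. Then $y\notin\partial\Sigma$.
\end{itemize}
Both statements remain true with their inequalities reversed.
\end{lemma}

\begin{proof}
(a) For small $\ve>0$, let $\zeta=(\phi-u+\ve)_+$ near $y$ and $\zeta=0$
elsewhere. By monotonicity of $a$ and the divergence theorem,
\[
0\le\int_\Sigma\bigl(a(\nabla\phi)-a(\nabla u)\bigr)\cdot\nabla\zeta
\le\int_\Sigma\bigl(-\Delta_p^H\phi-f(u)\bigr)\zeta .
\]
Divide by $\int_\Sigma\zeta>0$ and let $\ve\to0$. The support of $\zeta$
shrinks to $y$, which gives the claim.

(b) If $y\in\partial\Sigma$, there is a nonzero affine function $\ell$ with
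$\ell(y)=0$ and $\ell\ge0$ in $\Sigma$. Put
\[
\tilde\phi(x)=\phi(x)-\theta\ell(x)+K\ell(x)^2-|x-y|^2 .
\]
If $\theta>0$ is small and fixed, then for every $K>0$ the function
$\tilde\phi$ satisfies the hypotheses of (a) in some neighborhood of $y$.
However, $-\Delta_p^H\tilde\phi(y)\to-\infty$ as $K\to\infty$, which
contradicts (a).

For the reversed statements, apply the same argument to $-u$ and $-\phi$.
\end{proof}

We also need the Pohozaev identity at this level of regularity.

\begin{lemma}\label{lem:pohozaev}
If $u$ is Lipschitz, then $f(u)$ and $G(u)$ belong to $L^1(\Omega)$, and
$\int_\Omega G(u)=0$.
\end{lemma}

\begin{proof}
Let $\chi_\ve(t)=\min\{1,(t-\ve)_+/\ve\}$. By \eqref{eq:weak},
\begin{equation}\label{eq:flux}
0\le\int_\Omega\chi_\ve'(u)w^p=\int_\Omega\chi_\ve(u)f(u).
\end{equation}
In case (G) the set $\{f(u)>0\}$ is bounded, so Fatou's lemma gives
$f(u)\in L^1(\Omega)$. In case (S) this is clear. Testing with $(u-\ve)_+$ and
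letting $\ve\to0$ gives $\int_\Omega w^p=\int_\Omega uf(u)$. It remains to
prove that $F(u)\in L^1(\Omega)$ and
\begin{equation}\label{eq:poh}
n\int_\Omega F(u)=\frac{n-p}p\int_\Omega w^p .
\end{equation}

Let $\eta\in C_c^\infty(\R^n)$, with $u>0$ on
$\bS\cap\operatorname{supp}\eta$. For small $|s|$ the map
$T_s(x)=(1+s\eta(x))x$ is a diffeomorphism preserving $\Sigma$. Put
$u_s=u\circ T_s$. Convexity and \eqref{eq:weak} give
\[
\frac1p\int_\Sigma\bigl(H(\nabla u_s)^p-w^p\bigr)
\ge\int_\Sigma f(u)(u_s-u).
\]
Both sides vanish at $s=0$ and are differentiable there; for the left side,
change variables by $T_s$. Their derivatives must therefore agree. Integrating
by parts on the right and using $x\cdot\nu=0$, we obtain
\begin{equation}\label{eq:inner}
\int_\Omega\eta\Bigl(nF(u)-\frac{n-p}pw^p\Bigr)
+\int_\Omega\Bigl[\Bigl(F(u)-\frac{w^p}p\Bigr)x
+(x\cdot\nabla u)\,a(\nabla u)\Bigr]\cdot\nabla\eta=0 .
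\end{equation}
By mollification, \eqref{eq:inner} holds for Lipschitz $\eta$ with compact
support in $\bS\cap\{u>0\}$.

In case (S), take $\eta=\chi_\ve(u)$. The second integral becomes
\[
\int_\Omega\chi_\ve'(u)\,(x\cdot\nabla u)
\Bigl(\int_0^uf+\frac{w^p-\tau^p}{p'}\Bigr).
\]
The part containing $\int_0^uf$ is bounded by $C|\{\ve<u<2\ve\}|$, which tends
to $0$. On this set $w\,|w^p-\tau^p|\le o(1)w^p$, both for $\tau>0$ and for
$\tau=0$. Hence the other part tends to $0$ by \eqref{eq:flux}, and
\eqref{eq:poh} follows.

In case (G), take $\eta=\eta_0(x/k)$ for a standard cutoff $\eta_0$, and let
$J(k)=\int_\Omega\eta F(u)$. Then \eqref{eq:inner} reads
\[
nJ(k)-kJ'(k)=\frac{n-p}p\int_\Omega w^p+o(1)\qquad\text{as }k\to\infty .
\]
Since $F(u)\to0$ at infinity, $k^{-n}J(k)\to0$. Integrating $(k^{-n}J)'$ from
$k$ to $\infty$ gives $nJ(k)\to\frac{n-p}p\int_\Omega w^p$. As $F(u)<0$
outside a bounded set, $F(u)$ is integrable and \eqref{eq:poh} holds.
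\end{proof}

\section{Derivation of the two-point inequality}\label{sec:two}

\subsection{A model case}

Let $p=2$ and $f=1$. The radial solutions are $U=m-r^2/(2n)$, and they satisfy
$|U'|=\psi(U)$ with $\psi(t)^2=\frac2n(m-t)$. The slope $\psi(0)$ exceeds
$\tau$ exactly when $m>n\tau^2/2$. At this threshold, \eqref{eq:goal} is
Weinberger's inequality $w^2+\frac2nu\le\tau^2$. Moreover, $h(t)=nt/2$
satisfies
\begin{equation}\label{eq:h}
h'\psi^p=hf-G,\qquad h(0)=0 .
\end{equation}
Testing the equation with $h(u)$ and using Lemma \ref{lem:pohozaev} gives
\begin{equation}\label{eq:defect}
\int_\Omega h'(u)\bigl(\psi(u)^p-w^p\bigr)=0 .
\end{equation}
Since $h'>0$, the gradient bound is an equality. For general $f$ neither
$\psi$ nor $h$ is explicit, but the same two steps can be carried out.

\subsection{The inequality for a general profile}

Let $\psi\in C^1([0,M])$ be positive, with $\psi(0)>\tau$. Let $g$ be a
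primitive of $-1/\psi$, extended to a $C^2$ function with $g'<0$ near $[0,M]$.
Set
\[
\rho=g(u),\qquad \kappa=(p-1)\psi'+f\psi^{1-p},\qquad
\Lambda=\bigl\|w/\psi(u)\bigr\|_{L^\infty(\Sigma)}\in(0,\infty].
\]
As $\Sigma$ is convex, $\Lambda$ is the Lipschitz constant of $\rho$ on $\bS$
with respect to $H_0$. Since $a(\nabla u)=-\psi(u)^{p-1}a(\nabla\rho)$, in
$\Omega\cap\{\nabla u\ne0\}$ we have
\begin{equation}\label{eq:rho}
\Delta_p^H\rho=\tr\bigl(Da(\nabla\rho)D^2\rho\bigr)
=\kappa(u)+(p-1)\psi'(u)\bigl(H(\nabla\rho)^p-1\bigr).
\end{equation}

\begin{lemma}\label{lem:two-point}
If $\Lambda>1$, there are $\bar x,\bar y\in\bS$ with
$\rho(\bar y)>\rho(\bar x)$ such that
\begin{equation}\label{eq:two-point}
\beta^2\kappa(u(\bar y))-\alpha^2\kappa(u(\bar x))
\le(n-1)\frac{(\beta-\alpha)^2}{H_0(\bar y-\bar x)}
\qquad\text{for all }\alpha,\beta\in\R .
\end{equation}
\end{lemma}

\begin{proof}
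The function
\[
Z(x,y)=\rho(y)-\rho(x)-H_0(y-x)
\]
is positive somewhere in $\bS\times\bS$. Since $\rho$ is bounded and tends to
$g(0)$ at infinity, $Z$ attains its maximum at some $(\bar x,\bar y)$. Then
$\rho(\bar y)>\rho(\bar x)$, that is, $u(\bar x)>u(\bar y)$.

We have $u(\bar y)>0$. Otherwise we are in case (S), and $\psi(0)>\tau$ implies
that the Lipschitz constant of $\rho$ near $\bar y$ is less than $1$. Moving
$\bar y$ slightly towards $\bar x$ would then increase $Z$.

Next we perturb $Z$ so that its maximum is interior. Put
\[
e=\nabla H_0(\bar y-\bar x),\qquad A=Da(e)=Da(-e),\qquad
|z|_A^2=A^{-1}z\cdot z .
\]
Fix a Euclidean ball of radius $c$ and center $z_0$ contained in $\Sigma$. For
small $\delta>0$ let $x_\delta=(1-\delta)\bar x+\delta z_0$ and
$y_\delta=(1-\delta)\bar y+\delta z_0$. The balls of radius $c\delta$ about
these points lie in $\Sigma$, so
\begin{equation}\label{eq:strict}
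(z-x_\delta)\cdot\nu(z)\ge c\delta,\qquad
(z-y_\delta)\cdot\nu(z)\ge c\delta\qquad\text{for a.e. }z\in\partial\Sigma .
\end{equation}
Let $(x,y)$ be a maximum point in $\bS\times\bS$ of
\[
Z_\delta(x,y)=Z(x,y)-\frac\delta2\bigl(|x-x_\delta|_A^2+|y-y_\delta|_A^2\bigr).
\]
Since $(\bar x,\bar y)$ maximizes $Z$, the penalty at $(x,y)$ is at most the
penalty at $(\bar x,\bar y)$. Thus $|x-\bar x|+|y-\bar y|\le C\delta$. In
particular, $x\ne y$ and $u(x),u(y)>0$.

The point $y$ maximizes $\rho-\varphi$, where
$\varphi(z)=H_0(z-x)+\frac\delta2|z-y_\delta|_A^2$. For $|z-y|\le\delta$ we have
$\nabla H_0(z-x)=e+O(\delta)$, so Taylor's formula and \eqref{eq:dual} give
\[
a(\nabla\varphi(z))=\frac{z-x}{H_0(z-x)}+\delta(z-y_\delta)+O(\delta^3).
\]
By \eqref{eq:cone} and \eqref{eq:strict},
$a(\nabla\varphi)\cdot\nu\ge c\delta^2/2$ on $\partial\Sigma$ near $y$ when
$\delta$ is small. The function $\phi=g^{-1}(\varphi-\varphi(y)+\rho(y))$
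touches $u$ from below at $y$, and $a(\nabla\phi)$ is a negative multiple of
$a(\nabla\varphi)$. Lemma \ref{lem:contact}(b) shows that $y\in\Sigma$.
Likewise, $x$ maximizes
$-\rho(z)-H_0(z-y)-\frac\delta2|z-x_\delta|_A^2$, and the reversed form of
Lemma \ref{lem:contact}(b) gives $x\in\Sigma$.

The first-order conditions now show that $\nabla\rho(x)$ and $\nabla\rho(y)$
equal $e+O(\delta)$. Hence $\rho$ is $C^2$ near both points. Let
$S_x=Da(\nabla\rho(x))^{1/2}$ and $S_y=Da(\nabla\rho(y))^{1/2}$. We sum the
second derivatives of $Z_\delta$ in the directions
$(\alpha S_xe_i,\beta S_ye_i)$, where $(e_i)$ is the standard basis. This gives
\[
\beta^2\Delta_p^H\rho(y)-\alpha^2\Delta_p^H\rho(x)
\le\tr\bigl((\beta S_y-\alpha S_x)^2D^2H_0(y-x)\bigr)+O(\delta).
\]
Let $\delta\to0$. By \eqref{eq:rho} and $H(e)=1$, the left side tends to the
left side of \eqref{eq:two-point}. The right side tends to
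$(\beta-\alpha)^2\Delta_p^HH_0(\bar y-\bar x)$. Finally, \eqref{eq:dual} gives
$\Delta_p^HH_0(z)=\dv(z/H_0(z))=(n-1)/H_0(z)$.
\end{proof}

\subsection{Choice of the profile}

For $m>b$ and a real number $d\in[n,n+1]$, let $U=U_{m,d}$ solve
\begin{equation}\label{eq:ode}
\bigl(r^{d-1}(-U')^{p-1}\bigr)'=r^{d-1}f(U),\qquad U(0)=m,\quad U'(0)=0,
\end{equation}
on the maximal interval $(0,R)$ where $U>0$ and $U'<0$. Near $r=0$ this is the
fixed point problem
\begin{equation}\label{eq:fixed}
U(r)=m-\int_0^r\Bigl(s\int_0^1\theta^{d-1}f(U(\theta s))\,d\theta
\Bigr)^{\frac1{p-1}}ds,
\end{equation}
which is a contraction because $f(m)>0$. Thus $U$ is unique and depends
continuously on $(m,d)$, in $C^1$ on compact subsets of $[0,R)$. The energy
\[
E=F(U)+\frac{|U'|^p}{p'}\qquad\text{satisfies}\qquad
E'=-\frac{d-1}r|U'|^p<0 .
\]
Let $r(t)$ be the inverse of $U$, and let $\psi_{m,d}(t)=-U'(r(t))$. Then
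\begin{equation}\label{eq:system}
r'=-\frac1\psi,\qquad (p-1)\psi'+f(t)\psi^{1-p}=\frac{d-1}r .
\end{equation}
We call $(m,d)$ \emph{crossing} if $R<\infty$, $U(R)=0$ and $|U'(R)|>\tau$. In
that case $\psi_{m,d}$ is positive and $C^1$ on $[0,m)$, and $E>0$ on $[0,R]$.

\begin{lemma}\label{lem:shooting}
\begin{itemize}
\item[(a)] The crossing pairs form an open subset of
$(b,\infty)\times[n,n+1]$. Among those with $m>M$, the map
$(m,d)\mapsto\psi_{m,d}\in C([0,M])$ is continuous.
\item[(b)] All pairs with $m$ large are crossing, and
$\min_{[0,L]}\psi_{m,d}\to\infty$ as $m\to\infty$, uniformly in $d$.
\item[(c)] Suppose that $m_*$ is the largest value of $m$ for which $(m,n)$ is
not crossing. Then $U=U_{m_*,n}$ satisfies $U\to0$ and $|U'|\to\tau$ as
$r\to R$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) For $r,\psi>0$, the system \eqref{eq:system} is smooth in $(r,\psi)$ and
continuous in $t\ge0$. Continuous dependence therefore extends down to $t=0$.

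(b) While $U\ge L$ we have $|U'|^{p-1}=f(L)r/d$. Hence $r(L)$ and $\psi(L)$
tend to infinity with $m$. For $t\le L$, \eqref{eq:system} gives $|\psi'|\le C$
as long as $\psi\ge1$. So $\psi\ge\psi(L)-CL$ on $[0,L]$.

(c) Letting $m\downarrow m_*$ shows that $E\ge0$ on $[0,R)$. Suppose that
$t_0=U(R^-)>0$. Then $U'\to0$ along a sequence $r\to R$, by maximality if
$R<\infty$ and by boundedness if $R=\infty$. Hence $F(t_0)\ge0$, which forces
$t_0>b$. Thus $f(U)\ge c>0$ on $[0,R)$ and $|U'|^{p-1}\ge cr/n$, a
contradiction. So $U\to0$. Since $E$ decreases to a nonnegative limit, $|U'|$
has a limit at least $\tau$. If this limit exceeded $\tau$, then $(m_*,n)$
would be crossing.
\end{proof}

\subsection{The multiplier used in the proof}

This is the only place where (F2) enters.

\begin{lemma}\label{lem:multiplier}
Assume {\rm(F2)}. Let $m_*$ be as in Lemma \ref{lem:shooting}{\rm(c)}, and let
$\psi=\psi_{m_*,n}$, with $\psi(m_*)=0$. There is $h\in C([0,m_*])$, Lipschitz
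on $[\ve,m_*]$ for each $\ve>0$, which satisfies \eqref{eq:h} and $h'>0$ on
$(0,m_*)$. Moreover, $hf=G$ at $m_*$.
\end{lemma}

\begin{proof}
With $U=U_{m_*,n}$, define
\[
I(r)=r^{n-1}|U'|^{p-1},\qquad Q(r)=r^nE-\frac{n-p}p\,UI .
\]
Then $I>0$ on $(0,R)$, $I(0)=Q(0)=0$, and
\[
I'=r^{n-1}f(U),\qquad Q'=r^{n-1}G(U).
\]
We also have $Q(R^-)=0$. If $R<\infty$, this follows from Lemma
\ref{lem:shooting}(c). If $R=\infty$, then $\tau=0$ and $U(H_0(x))$ is a
Lipschitz solution of type (G) in $\R^n$, so it follows from Lemma
\ref{lem:pohozaev}.

Set $h(t)=Q(r(t))/I(r(t))$. Differentiation gives $h'\psi^p=hf-G$, and we claim
that $hf>G$ on $(0,m_*)$. By (F1) and (F2), $G<0$ on $(0,b]$ and just to the
right of $b$. Since $Q$ vanishes at both ends, (F2) gives $t_1\in(b,m_*)$ with
$G<0$ on $(0,t_1)$ and $G>0$ on $(t_1,m_*]$. Hence $Q$ first increases and then
decreases, so $h>0$. Writing $r=r(t)$, we distinguish three cases.

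If $t_1\le t<m_*$, then $Q(r)=\int_0^r\Phi(U)I'\,ds>\Phi(t)I(r)$. Multiplying
by $f(t)/I(r)>0$ gives the claim. If $b\le t<t_1$, then $hf\ge0>G$. If
$0<t<b$, then
\[
Q(r)=\int_r^R\Phi(U)\,(-I')\,ds<\Phi(t)\bigl(I(r)-I(R^-)\bigr)\le\Phi(t)I(r).
\]
Thus $h<\Phi$ on $(0,b)$, and multiplying by $f<0$ again gives the claim.

Next, $h(0^+)=0$. If $\tau>0$, this holds because $Q(R)=0<I(R)$. If $\tau=0$,
then $0<h<\Phi$ on $(0,b)$, and $\Phi(0^+)=n\lim_{t\to0}F/f$. This limit is
zero, since otherwise $(\log|F|)'$ would be bounded near $0$, although
$F(0)=0$.

Finally, for $t$ near $m_*$ the number $h(t)$ is an average of $\Phi$ over
$[t,m_*]$, so $|h-\Phi|\le C(m_*-t)$. By \eqref{eq:fixed},
$\psi^p\ge c(m_*-t)$ there. Hence $h'=f(h-\Phi)/\psi^p$ is bounded near $m_*$,
and $h(m_*)=\Phi(m_*)$.
\end{proof}

\section{Proof of Theorem \ref{thm:general}}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{thm:general}]
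The first three steps prove the gradient estimate \eqref{eq:goal}.

\medskip
\noindent\textbf{Step 1:} A crude bound.

Let $\psi$ solve $(p-1)\psi'+f\psi^{1-p}=-t$ with $\psi(0)$ large. Since
$\psi'$ is bounded as long as $\psi\ge1$, the solution exists and is positive
on $[0,M]$. For this profile $\kappa(t)=-t$. If $\Lambda>1$, then
\eqref{eq:two-point} with $\alpha=\beta=1$ gives $u(\bar x)\le u(\bar y)$,
contrary to $\rho(\bar y)>\rho(\bar x)$. Hence $\Lambda\le1$, and $u$ is
Lipschitz on $\bS$.

\medskip
\noindent\textbf{Step 2:} Continuity in the height.

Let $m_0\ge M$, and suppose that $(m,n)$ is crossing for every $m\ge m_0$. By
Lemma \ref{lem:shooting}(a), (b) and compactness, the same is true of $(m,d)$
for all $d>n$ close to $n$. We claim that, for these $d$,
\begin{equation}\label{eq:family}
w\le\psi_{m,d}(u)\quad\text{in }\Omega,\qquad\text{for all }m>m_0 .
\end{equation}
Fix $d$ and let $\Lambda(m)=\|w/\psi_{m,d}(u)\|_{L^\infty(\Sigma)}$. By Step 1
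and Lemma \ref{lem:shooting}, $\Lambda$ is finite and continuous on
$(m_0,\infty)$, and $\Lambda(m)\le1$ for large $m$.

Suppose that $\Lambda(m)>1$. Apply Lemma \ref{lem:two-point} with
$\psi=\psi_{m,d}$ and $g(t)=r(t)$. By \eqref{eq:system},
$\kappa(u)=(d-1)/\rho$. Taking $\alpha=\rho(\bar x)$ and
$\beta=\rho(\bar y)>\alpha$, we get
\[
(d-1)(\beta-\alpha)\le(n-1)\frac{(\beta-\alpha)^2}{H_0(\bar y-\bar x)}
\le(n-1)\Lambda(m)(\beta-\alpha).
\]
Thus $\Lambda$ takes no value in the interval $\bigl(1,\frac{d-1}{n-1}\bigr)$.
By continuity, $\Lambda\le1$ on $(m_0,\infty)$, which is \eqref{eq:family}.

\medskip
\noindent\textbf{Step 3:} The sharp estimate.

We first show that Step 2 cannot apply with $m_0=M$. Suppose it does. Fix
$d>n$ as there, and choose $x_1\in\bS$ with $u(x_1)=M$. By \eqref{eq:family},
$U_{m,d}^{-1}(u)$ is $1$-Lipschitz with respect to $H_0$ for every $m>M$. Its
value at $x_1$ tends to $0$ as $m\downarrow M$. Therefore
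\[
u(x)\ge U_{M,d}\bigl(H_0(x-x_1)\bigr)\qquad\text{for $x\in\bS$ near }x_1 .
\]
Take $d_1\in(n,d)$ and set
\[
\phi(x)=M-\frac1{p'}\Bigl(\frac{f(M)}{d_1}\Bigr)^{\frac1{p-1}}H_0(x-x_1)^{p'},
\qquad\text{so that}\qquad a(\nabla\phi)=-\frac{f(M)}{d_1}(x-x_1).
\]
By \eqref{eq:fixed}, $M-U_{M,d}(r)\sim\frac1{p'}(f(M)/d)^{1/(p-1)}r^{p'}$ as
$r\to0$. Hence $\phi<u$ near $x_1$, except at $x_1$. By \eqref{eq:cone},
$a(\nabla\phi)\cdot\nu\le0$. Lemma \ref{lem:contact}(a) yields
$nf(M)/d_1\ge f(M)$, which is false because $f(M)>0$.

Consequently there is a largest $m_*$ for which $(m_*,n)$ is not crossing, and
$m_*\ge M$. Put $U=U_{m_*,n}$ and $\psi=\psi_{m_*,n}$. By Lemma
\ref{lem:shooting}(c), $U$ maps $[0,R)$ onto $(0,m_*]$. Step 2 applies to every
$m_0>m_*$. Letting $d\downarrow n$ and then $m\downarrow m_*$ in
\eqref{eq:family}, we obtain
\begin{equation}\label{eq:sharp}
w\le\psi(u)\qquad\text{in }\Omega ,
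\end{equation}
where both sides vanish if $u=m_*$. This is \eqref{eq:goal}.

\medskip
\noindent\textbf{Step 4:} Equality holds.

Let $h$ be given by Lemma \ref{lem:multiplier}. Test \eqref{eq:weak} with
$(h(u)-h(\ve))_+$ and let $\ve\to0$. Since $h(0)=0$ and $f(u)\in L^1(\Omega)$,
monotone and dominated convergence give
\[
\int_\Omega h'(u)w^p=\int_\Omega h(u)f(u).
\]
By \eqref{eq:h} and Lemma \ref{lem:pohozaev}, the right side equals
$\int_\Omega h'(u)\psi(u)^p$. Here the integrands containing $h'$ are read as
zero on $\{u=m_*\}$. Thus \eqref{eq:defect} holds. Together with
\eqref{eq:sharp} and $h'>0$, it shows that
\[
w=\psi(u)>0\qquad\text{in }\Omega':=\Omega\cap\{u<m_*\}.
\]

\medskip
\noindent\textbf{Step 5:} Symmetry.

In $\Omega'$ the function $\rho=U^{-1}(u)$ is $C^2$ and $H(\nabla\rho)=1$. By
\eqref{eq:rho} and \eqref{eq:system}, the field
$N=a(\nabla\rho)=\nabla H(\nabla\rho)$ satisfies $\dv N=(n-1)/\rho$. Also
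$N\cdot\nabla\rho=1$. Differentiating $H(\nabla\rho)=1$ gives $D^2\rho\,N=0$,
and hence $DN\,N=0$. Therefore $X=\rho N$ satisfies
\[
\dv X=n,\qquad DX\,X=X .
\]
For every $C^1$ vector field, in the sense of distributions,
\[
\tr\bigl((DX)^2\bigr)-(\dv X)^2=\dv\bigl(DX\,X-(\dv X)X\bigr).
\]
It follows that $\tr((DX)^2)=n$. Since
$X=\nabla(\frac12H^2)(\nabla(\frac12\rho^2))$, the matrix $DX$ is the product
of a symmetric positive definite matrix and a symmetric matrix. So it is
diagonalizable with real eigenvalues $\mu_i$, and
$\sum_i(\mu_i-1)^2=n-2n+n=0$. Thus $DX$ is the identity.

Let $D$ be a component of $\Omega'$. Then $X=x-x_0$ in $D$ for some
$x_0\in\R^n$, and \eqref{eq:dual} gives $\rho=H_0(X)=H_0(x-x_0)$. Hence $D$ is
an open subset of
\[
D^*=\bigl(\Sigma\cap W_R(x_0)\bigr)\setminus\{x_0\},
\]
which is connected because $n\ge2$. At a point of $D^*\cap\overline D$ we have
$u=U(H_0(x-x_0))\in(0,m_*)$, so the point lies in $D$. Therefore $D=D^*$. By
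continuity $u=0$ on $\Sigma\cap\partial W_R(x_0)$. Since $\Omega$ is
connected,
\[
\Omega=\Sigma\cap W_R(x_0),\qquad u=U\bigl(H_0(x-x_0)\bigr)\quad\text{in }\Omega .
\]

The field $a(\nabla u)$ is now a negative multiple of $x-x_0$. So
\eqref{eq:weak} implies $(x-x_0)\cdot\nu=0$ a.e.\ on
$\partial\Sigma\cap W_R(x_0)$, and \eqref{eq:cone} gives $x_0\cdot\nu=0$ there.
The first of these relations says that the indicator function of $\Sigma$ is,
within $W_R(x_0)$, invariant under dilations about $x_0$. Hence $x_0\in\bS$
and $m_*=M\le L$, so $U$ solves \eqref{eq:ode} with the original $f$.

Finally, $U$ was defined in terms of $n,p,f,\tau$ and $L$ only. Any two
solutions can be treated with the same $L$, so they have the same $U$ and $R$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:nls} and \ref{thm:serrin}]
In both cases (F1) is clear and (F2) follows from \eqref{eq:examples}, so
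Theorem \ref{thm:general} applies. In Theorem \ref{thm:nls} we have
$\Omega=\Sigma$, hence $R=\infty$ and $x_0\cdot\nu=0$ a.e.\ on
$\partial\Sigma$. The indicator function of $\Sigma$ is therefore constant in
the direction $x_0$, that is, $\Sigma+\R x_0=\Sigma$.
\end{proof}

\begin{remark}[Further nonlinearities]\label{rem:examples}
With $\tau=0$, the criterion stated after Theorem \ref{thm:general} also
covers the following cases.
\begin{itemize}
\item $f=t^{q-1}-t^{s-1}$ with $1<s<q<p^*$. Replace $p$ by $s$ in the first
expression in \eqref{eq:examples}.
\item $f=t^{p-1}\log t$, for which $F/(tf)=\frac1p-\frac1{p^2\log t}$.
\item $f=t^{p-1}(t^k-b^k)(B^k-t^k)$ with $k>0$, $0<b<B$ and $F(B)>0$. Here
\[
\frac F{tf}=\frac1{p+2k}+\frac{c_1}{b^k-t^k}+\frac{c_2}{B^k-t^k},
\]
where $c_1,c_2>0$ because $F(b)<0<F(B)$, and the value at $t=0$ is $1/p$. For
$p=2$ this includes the unbalanced Allen--Cahn equation ($k=1$) and the
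cubic--quintic Schr\"odinger equation ($k=2$).
\end{itemize}
\end{remark}

\begin{remark}[Sharpness and scope]
The decay in (G) cannot be dropped, since \eqref{eq:nls} has nonradial bounded
positive solutions \cite{Dancer}. Without convexity of $\Sigma$, Serrin's
problem can have nonradial solutions even for constant $f$ \cite{IPW}. The
uniqueness in Theorem \ref{thm:general} can fail under (F1) alone \cite{DDG}.
We do not know whether the symmetry holds without (F2). The proof also does not
cover the pure Dirichlet problem in a Wulff ball, because Lemma
\ref{lem:two-point} uses the value of $H(\nabla u)$ on the boundary.
\end{remark}

\begin{thebibliography}{99}

\bibitem{ABM} V.~Agostiniani, S.~Borghini and L.~Mazzieri, On the Serrin
problem for ring-shaped domains, \emph{J. Eur. Math. Soc.} 27 (2025).

\bibitem{AFTL} A.~Alvino, V.~Ferone, G.~Trombetti and P.-L.~Lions, Convex
symmetrization and applications, \emph{Ann. Inst. H. Poincar\'e Anal. Non
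Lin\'eaire} 14 (1997).

\bibitem{AndrewsClutterbuck} B.~Andrews and J.~Clutterbuck, Time-interior
gradient estimates for quasilinear parabolic equations, \emph{Indiana Univ.
Math. J.} 58 (2009).

\bibitem{AndrewsXiong} B.~Andrews and C.~Xiong, Gradient estimates via
two-point functions for elliptic equations on manifolds, \emph{Adv. Math.} 349
(2019).

\bibitem{BakryQian} D.~Bakry and Z.~Qian, Some new results on eigenvectors via
dimension, diameter, and Ricci curvature, \emph{Adv. Math.} 155 (2000).

\bibitem{BerestyckiPacella} H.~Berestycki and F.~Pacella, Symmetry properties
for positive solutions of elliptic equations with mixed boundary conditions,
\emph{J. Funct. Anal.} 87 (1989).

\bibitem{BianchiniCiraolo} C.~Bianchini and G.~Ciraolo, Wulff shape
characterizations in overdetermined anisotropic elliptic problems, \emph{Comm.
Partial Differential Equations} 43 (2018).

\bibitem{CianchiSalani} A.~Cianchi and P.~Salani, Overdetermined anisotropic
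elliptic problems, \emph{Math. Ann.} 345 (2009).

\bibitem{CFR} G.~Ciraolo, A.~Figalli and A.~Roncoroni, Symmetry results for
critical anisotropic $p$-Laplacian equations in convex cones, \emph{Geom.
Funct. Anal.} 30 (2020).

\bibitem{CiraoloRoncoroni} G.~Ciraolo and A.~Roncoroni, Serrin's type
overdetermined problems in convex cones, \emph{Calc. Var. Partial Differential
Equations} 59 (2020).

\bibitem{CFV} M.~Cozzi, A.~Farina and E.~Valdinoci, Gradient bounds and
rigidity results for singular, degenerate, anisotropic partial differential
equations, \emph{Comm. Math. Phys.} 331 (2014).

\bibitem{DPR} L.~Damascelli, F.~Pacella and M.~Ramaswamy, Symmetry of ground
states of $p$-Laplace equations via the moving plane method, \emph{Arch.
Ration. Mech. Anal.} 148 (1999).

\bibitem{Dancer} E.~N.~Dancer, New solutions of equations on $\R^n$,
\emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci.} 30 (2001).

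\bibitem{DDG} J.~D\'avila, M.~del Pino and I.~Guerra, Non-uniqueness of
positive ground states of non-linear Schr\"odinger equations, \emph{Proc. Lond.
Math. Soc.} 106 (2013).

\bibitem{DPV} S.~Dipierro, G.~Poggesi and E.~Valdinoci, Radial symmetry of
solutions to anisotropic and weighted diffusion equations with discontinuous
nonlinearities, \emph{Calc. Var. Partial Differential Equations} 61 (2022).

\bibitem{ErbeTang} L.~Erbe and M.~Tang, Uniqueness theorems for positive radial
solutions of quasilinear elliptic equations in a ball, \emph{J. Differential
Equations} 138 (1997).

\bibitem{GarofaloLewis} N.~Garofalo and J.~L.~Lewis, A symmetry result related
to some overdetermined boundary value problems, \emph{Amer. J. Math.} 111
(1989).

\bibitem{GNN} B.~Gidas, W.-M.~Ni and L.~Nirenberg, Symmetry of positive
solutions of nonlinear elliptic equations in $\R^n$, in \emph{Mathematical
Analysis and Applications, Part A}, Academic Press, 1981.

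\bibitem{IPW} A.~Iacopetti, F.~Pacella and T.~Weth, Existence of nonradial
domains for overdetermined and isoperimetric problems in nonconvex cones,
\emph{Arch. Ration. Mech. Anal.} 245 (2022).

\bibitem{Kroger} P.~Kr\"oger, On the spectral gap for compact manifolds,
\emph{J. Differential Geom.} 36 (1992).

\bibitem{Kwong} M.~K.~Kwong, Uniqueness of positive solutions of
$\Delta u-u+u^p=0$ in $\R^n$, \emph{Arch. Ration. Mech. Anal.} 105 (1989).

\bibitem{LLW} S.~Lee, K.~Li and J.~Wei, A sharp gradient Harnack estimate for
the Lane--Emden system, arXiv preprint, October 2026.

\bibitem{JiaLi} J.~Li, Critical $p$-Laplace equation on complete manifolds with
convex boundary, arXiv:2612.03096.

\bibitem{Lions} P.-L.~Lions, Two geometrical properties of solutions of
semilinear problems, \emph{Applicable Anal.} 12 (1981).

\bibitem{LPT} P.-L.~Lions, F.~Pacella and M.~Tricarico, Best constants in
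Sobolev inequalities for functions vanishing on some part of the boundary and
related questions, \emph{Indiana Univ. Math. J.} 37 (1988).

\bibitem{Modica} L.~Modica, A gradient bound and a Liouville theorem for
nonlinear Poisson equations, \emph{Comm. Pure Appl. Math.} 38 (1985).

\bibitem{PacellaTralli} F.~Pacella and G.~Tralli, Overdetermined problems and
constant mean curvature surfaces in cones, \emph{Rev. Mat. Iberoam.} 36 (2020).

\bibitem{PucciSerrin} P.~Pucci and J.~Serrin, Uniqueness of ground states for
quasilinear elliptic operators, \emph{Indiana Univ. Math. J.} 47 (1998).

\bibitem{Serra} J.~Serra, Radial symmetry of solutions to diffusion equations
with discontinuous nonlinearities, \emph{J. Differential Equations} 254 (2013).

\bibitem{Serrin} J.~Serrin, A symmetry problem in potential theory, \emph{Arch.
Ration. Mech. Anal.} 43 (1971).

\bibitem{SerrinTang} J.~Serrin and M.~Tang, Uniqueness of ground states for
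quasilinear elliptic equations, \emph{Indiana Univ. Math. J.} 49 (2000).

\bibitem{SerrinZou} J.~Serrin and H.~Zou, Symmetry of ground states of
quasilinear elliptic equations, \emph{Arch. Ration. Mech. Anal.} 148 (1999).

\bibitem{Tolksdorf} P.~Tolksdorf, Regularity for a more general class of
quasilinear elliptic equations, \emph{J. Differential Equations} 51 (1984).

\bibitem{Valtorta} D.~Valtorta, Sharp estimate on the first eigenvalue of the
$p$-Laplacian, \emph{Nonlinear Anal.} 75 (2012).

\bibitem{WangXia} G.~Wang and C.~Xia, A characterization of the Wulff shape by
an overdetermined anisotropic PDE, \emph{Arch. Ration. Mech. Anal.} 199 (2011).

\bibitem{Weinberger} H.~F.~Weinberger, Remark on the preceding paper of Serrin,
\emph{Arch. Ration. Mech. Anal.} 43 (1971).

\end{thebibliography}

\end{document}
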